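\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rk}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Li}{\mathcal L}
\newcommand{\Sol}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\CP}{\mathbb{CP}}

\title{Non-K\"ahler shrinking Ricci solitons in dimension four from ALE spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct gradient shrinking Ricci solitons of dimension four that are neither Einstein nor K\"ahler, on infinitely many simply connected manifolds. They are obtained from hyperk\"ahler ALE spaces by inserting one Taub--NUT bubble of the opposite orientation. One family is asymptotically conical and consists of singularity models of closed Ricci flows. A second family lives on $\CP^2\#N\overline{\CP}{}^2$ for a set of integers $N$ of density one. In particular, the Hitchin--Thorpe inequality fails for compact shrinking solitons.
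\end{abstract}
\maketitle

\section{Introduction}

A complete Riemannian manifold $(M,g)$ is a shrinking Ricci soliton if
\begin{equation}\label{soliton}
\Sol_\kappa(g,X):=\Ric(g)+\tfrac12\Li_Xg-\kappa g=0
\end{equation}
for a vector field $X$ and a constant $\kappa>0$. It is a gradient soliton if $X=\nabla f$. These spaces model finite-time singularities of the Ricci flow. In dimension four, the smooth examples known to us are, up to quotients, Einstein manifolds, products, and a short list of K\"ahler solitons \cite{Koi,Cao96,WZ,FIK,BCCD}. Cao \cite{Cao} has asked whether there are compact examples that are not Einstein, K\"ahler or products, and whether compact four-dimensional examples satisfy the Hitchin--Thorpe inequality $2\chi\ge3|\mathrm{sign}|$.

We answer both questions, and the noncompact analogue of the first. Our starting point is the class of hyperk\"ahler asymptotically locally Euclidean (ALE) spaces, whose stability under the Ricci flow was proved by Deruelle and Kr\"oncke \cite{DK}. The first result is the following.

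\begin{theo}\label{main-AC}
For every sufficiently large integer $N$ there is a complete, simply connected, asymptotically conical gradient shrinking Ricci soliton $(M_N^4,g)$ with $b_2(M_N)=N$ and with one end, diffeomorphic to $\R\times S^3/\mathbb Z_{N-1}$. It is not K\"ahler for any complex structure. It models a finite-time singularity of a Ricci flow on a closed four-manifold.
\end{theo}

The end of these solitons can be closed up.

\begin{theo}\label{main-compact}
Let $N$ be sufficiently large and assume that
\begin{equation}\label{nonres}
|N-1-j(j+1)|\ge (N-1)^{1/4}\qquad\text{for all integers }j\ge0.
\end{equation}
Then $\CP^2\#N\overline{\CP}{}^2$ carries a gradient shrinking Ricci soliton. It is neither Einstein nor K\"ahler, and $2\chi-3|\mathrm{sign}|=9-N<0$.
\end{theo}

\begin{rk}
Condition \eqref{nonres} holds on a set of density one, which contains all $N=n^2+1$. It excludes a resonance, and we do not know whether it is necessary. We have no explicit lower bound for $N$.
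\end{rk}

Here is the mechanism. Take the Gibbons--Hawking space whose $N$ centres form a regular polygon. It is stable, and rescaling the polygon gives an element $o$ of the $L^2$ kernel of its Lichnerowicz operator. This element obstructs any deformation to a shrinking soliton, the obstruction being $\kappa\|o\|^2_{L^2}$. Now add a centre of the opposite orientation in the middle of the polygon. For large $N$ this is a small perturbation, and it contributes to the obstruction with the opposite sign. The two contributions cancel for $\kappa\approx2/N$.

The main difficulty is that the ALE spaces collapse as $N\to\infty$. We need a version of the strong positivity of the Lichnerowicz operator used in \cite{DK}, with control of the constant. We show that, on symmetric configurations, it degenerates only like a power of $\log N$. Moreover, $|o|$ is of order $N$ near the centres, so the quadratic terms appear to be as large as the obstruction itself. We control them through the Bianchi identity.

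We now discuss related work. Angenent and Knopf \cite{AK} found non-K\"ahler asymptotically conical shrinking solitons in dimensions $5$ to $9$. The Hitchin--Thorpe inequality is known for solitons under extra hypotheses, see for instance \cite{Ma}. For recent work on the Einstein case see \cite{LS}. Several of our ingredients are familiar. Fixed points of both orientations appear in \cite{GH79}, and bubbles of opposite orientations are glued in \cite{BK}. Gibbons--Hawking metrics with short fibres are used in \cite{Fos}. The tensor $o$ and its role as an obstruction are studied in \cite{Biq,BH}, and in \cite{DO} for the Ricci flow. The model that closes the end is a Calabi-type soliton as in \cite{Koi,Cao96,FIK}.

Section \ref{sec-ALE} contains the uniform analysis on the ALE spaces. Section \ref{sec-sol} solves \eqref{soliton} up to a one-dimensional obstruction, computes it, and proves Theorem \ref{main-AC}. Section \ref{sec-cap} closes the end and proves Theorem \ref{main-compact}.

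\section{ALE spaces}\label{sec-ALE}

Throughout, $N$ is large, $\eps=1/N$ and $k=N-1$. \emph{We write $A\lesssim B$ if $A\le C(\log N)^CB$ with $C$ independent of $N$.} Let $L_g$ be the Lichnerowicz Laplacian, equal to $\Delta+2\Rm*$ when $g$ is Ricci-flat. Let $\beta_g=\dv-\frac12\nabla\tr$, and let $V(g,\bar g)^l=g^{ij}(\Gamma(g)-\Gamma(\bar g))^l_{ij}$ be the DeTurck field. Its linearization at $g=\bar g$ is $\beta_{\bar g}$, and
\[
2D\Ric_g(h)=-L_gh+\Li_{\beta_gh}\,g .
\]

\subsection{Analysis on Gibbons--Hawking spaces}
Let $U>0$ be harmonic on a domain of $\R^3$. Consider a circle bundle over it with a connection form $\eta$ of period $2\pi\eps$ such that $d\eta=*dU$. The metric $U\,dx^2+U^{-1}\eta^2$ is hyperk\"ahler. It extends smoothly over a pole $\eps/(2|x-p|)$ of $U$ by adding a fixed point of the circle action \cite{GH78}. On circle-invariant functions its Laplacian is $U^{-1}\Delta_x$. We integrate against $d\mu=d\mathrm{vol}/(2\pi\eps)=U\,dx$.

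The forms $\omega^a=\eta\wedge dx^a-U*dx^a$ are parallel. A circle-invariant traceless symmetric tensor can be written as
\[
h=\sum_a\omega^a\circ\Omega_a,\qquad \Omega_a=\eta\wedge\varphi^a+U*\varphi^a,
\]
where $\varphi=(\varphi^a)$ is a triple of vector fields on $\R^3$. The norm $|h|$ is a constant multiple of $|\varphi|$. The operator $-L$ acts as the Hodge Laplacian on each $\Omega_a$, and
\[
d\Omega_a=-\eta\wedge d\varphi^a+(U\dv\varphi^a+2\nabla U\cdot\varphi^a)\,dx^1\wedge dx^2\wedge dx^3 .
\]
Hence $Q(h):=\int(|\nabla h|^2-2\langle\Rm*h,h\rangle)\,d\mu$ satisfies
\begin{equation}\label{Q}
Q(h)=c\int_{\R^3}|\curl\varphi|^2+|\dv\varphi+2\nabla\log U\cdot\varphi|^2\,dx
\end{equation}
for a universal $c>0$. On pure trace tensors $Q(h)=\int|\nabla h|^2d\mu$.

From now on let
\[
p_j=\big(\cos\tfrac{2\pi j}N,\sin\tfrac{2\pi j}N,0\big),\qquad U=\frac\eps2\sum_{j=1}^N\frac1{|x-p_j|},
\]
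and let $(M_0,g_0)$ be the resulting ALE space. The dihedral group $D_N\subset SO(3)$ of the polygon lifts to isometries that preserve $\eta$. We call a tensor \emph{invariant} if it is preserved by these lifts and by the circle action. \emph{All tensors and cutoff functions below are invariant}, except in the decomposition used in Lemma \ref{cap-linear}. If $h$ is invariant, then $\varphi$ is $D_N$-equivariant. Note that $D_N$ fixes no nonzero vector, and that the stabilizer of $p_j$ fixes only $\R p_j$.

Put
\[
r=|x|,\qquad d=\min_j|x-p_j|,\qquad r_0=\eps(\log N)^{-2},\qquad D=\{d\ge r_0\}.
\]
Then $|\nabla U|\le U/d$ and $U(0)=\frac12$, $\nabla U(0)=0$. On $\{r\le3\}$ we have $C^{-1}\le U\le C(\log N+\eps/d)$. On $\{r\geq2\}$ we have $U=\frac1{2r}+O(r^{-3})$, uniformly in $N$.

Let $\ell$ be a smooth function comparable to $(Ud^2+\eps r_0)^{1/2}$. After unwrapping the circle, $g_0$ has uniformly bounded geometry on balls of radius $c\ell$. On $D$ this follows from the interior estimates for the positive harmonic function $U$. On $\{|x-p_j|\le2r_0\}$, the metric $(\eps r_0)^{-1}g_0$ converges smoothly to a Euclidean ball, because $2|x-p_j|U/\eps\to1$. We will often use
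\begin{equation}\label{ell}
\ell\gtrsim\eps,\qquad\int_{r\le3}\ell^{-2}d\mu\lesssim1,\qquad \|v/d\|_{L^2(\R^3)}\lesssim\|\nabla v\|_{L^2(\R^3)}\quad(v\in\dot H^1(\R^3)).
\end{equation}
The last inequality combines the usual Hardy inequality, at infinity and on the balls $B(p_j,\eps)$, with the logarithmic Hardy inequality in the planes normal to the unit circle.

The function $u=\eps\sum_j|x-p_j|$ is smooth on $M_0$ and satisfies $\Delta_{g_0}u=4$. Define
\[
o=\nabla^2u-g_0,\qquad Z=\chi_0\,\ell^{-2}o ,
\]
where the cutoff $\chi_0$ equals $1$ on $\{d\le\frac18\}$ and is supported in $\{d\le\frac14\}$.

\begin{lemma}\label{lemma-o}
The tensor $o$ is traceless and divergence-free, and $Lo=0$. We have $|o|\lesssim\ell^{-1}$ on $\{r\le3\}$ and $o=O(r^{-2})$ at infinity. Moreover,
\[
\int|o|^2d\mu=4\pi,\qquad\int\langle Z,o\rangle\,d\mu\gtrsim N^2,\qquad o(e_0,e_0)=-1\ \text{ over }x=0,
\]
where $e_0$ is the unit vector tangent to the circles.
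\end{lemma}
\begin{proof}
On a Ricci-flat manifold $L\nabla^2u=\nabla^2\Delta u$ and $\dv\nabla^2u=\nabla\Delta u$, which gives the first assertion. The bound on $\{r\le3\}$ follows from $|\nabla u|\le C$ and interior estimates at scale $\ell$.

Let $\gamma$ be the average of $(p_j\cdot x/r)^2$ over $j$. Then
\[
u=r+\frac{1-\gamma}{2r}+O(r^{-2}),\qquad U=\frac1{2r}\Big(1+\frac{3\gamma-1}{2r^2}+O(r^{-3})\Big).
\]
This gives the decay of $o$, and also $|\nabla u|_{g_0}^2-2u=-2/r+O(r^{-2})$. By the Bochner formula the Laplacian of this function is $2|o|^2$. Its flux at infinity is $8\pi$, so $\int|o|^2d\mu=4\pi$.

Finally, $o(e_0,e_0)=\frac12\nabla_xU^{-1}\cdot\nabla_xu-1$. This equals $-1$ at the origin. On the shells
\[
A_j=\{r_0\le|x-p_j|\le2r_0\}
\]
we have $\nabla_xu=\frac2\pi p_j+o(1)$ and $\eps\nabla_xU^{-1}=2\frac{x-p_j}{|x-p_j|}+o(1)$. So $|o|\ge cN$ on a fixed fraction of each of the $N$ shells. This gives the lower bound on $\int\langle Z,o\rangle d\mu$.
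\end{proof}

\subsection{Strong positivity with a logarithmic loss}
Let $\mathcal H$ be the completion of the compactly supported invariant symmetric tensors in the norm $\|h\|_*^2=\int(|\nabla h|^2+\ell^{-2}|h|^2)\,d\mu$.

\begin{prop}\label{positivity}
For every $h\in\mathcal H$ we have $\inf_{\alpha\in\R}\|h-\alpha o\|_*^2\lesssim Q(h)$.
\end{prop}
\begin{proof}
For pure trace tensors this follows from \eqref{ell}. By density we may assume that $h$ is traceless, smooth and compactly supported, with $Q(h)=1$. Norms in Steps 1--3 are Euclidean $L^2$ norms.

\emph{Step 1.} The field $\varphi$ is bounded. Put $q=\Delta_x^{-1}\dv\varphi$ and $\psi=\varphi-\nabla q$. Then $q$ is bounded, equivariant and tends to zero at infinity, and $\|\nabla\psi\|=\|\curl\varphi\|\lesssim1$. By \eqref{Q} and \eqref{ell},
\[
\|\psi/d\|\lesssim1,\qquad\|P\|\lesssim1,\qquad\text{where }P:=\Delta_xq+2\nabla\log U\cdot\nabla q .
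\]
Away from the $p_j$ we have $\Delta_x(Uq)=UP$. Let $H$ be the Newtonian potential of $UP$. Then $Uq-H$ is harmonic away from the $p_j$, has at most simple poles there, and vanishes at infinity. By equivariance it is a multiple of
\[
\frac\eps2\sum_j\frac{p_j}{|x-p_j|}=Ux-\frac b2,\qquad b:=\nabla_xu .
\]
Therefore, for some $\alpha\in\R$,
\[
\varphi=\psi+\nabla(H/U)+\alpha\varphi_0,\qquad\varphi_0:=I-\nabla(b/2U).
\]
The field $\varphi_0$ is bounded, is $O(r^{-2})$ at infinity, and makes the integrand of \eqref{Q} vanish. So it defines a smooth tensor $o'\in\mathcal H$ with $Lo'=0$.

\emph{Step 2.} Let $\tilde P$ be the function $U|P|$, replaced by its average on each ball $B(p_j,r_0/2)$. The mean of $U^2$ on these balls is $\lesssim1$, so $\|(1+r)\tilde P\|\lesssim1$. On $D$ we have $|\nabla H|\le CI_1\tilde P$ and $|H|\le CI_2\tilde P$, where $I_1,I_2$ are the Riesz potentials. Now use \eqref{ell}, the usual Hardy inequality and its dual, and the Cauchy--Schwarz inequality. They give
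\[
\|\nabla H/d\|_{L^2(D)}+\|\nabla H\|_{L^2(D)}+\|H/r\|_{L^2(D)}+\sup_D|H|\lesssim1 .
\]
In particular $\|\nabla(H/U)/d\|_{L^2(r\ge3)}\lesssim1$.

\emph{Step 3.} By equivariance, the means of $H$ and $b$ over $A_j$ are multiples of $p_j$. The second one is $(\frac2\pi+o(1))p_j$. Hence there is a number $\lambda$ with $|\lambda|\lesssim1$ such that $H'=H-\lambda b$ has mean zero on every $A_j$. On $D'=D\cap\{r\le3\}$ we have $|\nabla b|\le CU\lesssim1$, so $\|\nabla H'/d\|_{L^2(D')}\lesssim1$. We claim that also
\[
\|H'/d^2\|_{L^2(D')}\lesssim1 .
\]
The part of $D$ within distance $4\eps$ of the unit circle consists of $N$ cells of size $\eps$, each containing one shell $A_j$. There $\eps\lesssim d\lesssim\eps$, and the claim follows from the Poincar\'e inequality on each cell. The one-dimensional Hardy inequality along the rays normal to the circle extends it up to distance $\frac12$. The Poincar\'e inequality gives it on the rest of $D'$.

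Now $\nabla(H/U)+2\lambda\varphi_0=\nabla(H'/U)+2\lambda I$, and $|\nabla(H'/U)|\lesssim|\nabla H'|+|H'|/d$ on $D'$. Together with Step 2, this shows that $h'=h-(\alpha-2\lambda)o'$ satisfies $\int_D\ell^{-2}|h'|^2d\mu\lesssim1$.

\emph{Step 4.} Let $\chi$ equal $1$ on $\{d\le r_0\}$ and be supported in $\{d\le2r_0\}$. By \eqref{Q} and Step 3, $Q(\chi h')\lesssim1$. The support of $\chi$ consists of almost Euclidean balls of radius comparable to $\ell$. Thus $Q(\chi h')\ge c\int\ell^{-2}|\chi h'|^2d\mu$. Since $|\Rm|\le C\ell^{-2}$ and $Q(h')=1$, we conclude that $\|h'\|_*\lesssim1$.

This proves the proposition with $o'$ in place of $o$. Applying it to $h=o$ shows that $o$ and $o'$ are proportional.
\end{proof}

\begin{prop}\label{inverse-ALE}
Let $a\in(0,\frac12)$ and $\nu\in(1,2)$. Let $F$ be a compactly supported invariant tensor on $M_0$. Assume that on $\{r\le\frac12\}$, $\{\frac12\le r\le3\}$ and $\{r\ge3\}$ it is bounded by $(r+\eps)^{-2-a}$, $\ell^{-2}$ and $\ell^{-2-\nu}$, respectively. Then
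\[
-Lh-2tZ=F
\]
has a solution with $|t|\lesssim\eps$ and with $|h|\lesssim(r+\eps)^{-a}$, $1$, $\ell^{-\nu}$ on the three regions. The map $F\mapsto(h,t)$ is linear and does not depend on $a$ or $\nu$.
\end{prop}
\begin{proof}
Choose $t$ such that $F+2tZ$ is orthogonal to $o$. By \eqref{ell} and Lemma \ref{lemma-o}, $|t|\lesssim\eps$, so $|tZ|\lesssim\ell^{-2}$. The functional $\int\langle F+2tZ,\cdot\rangle d\mu$ has norm $\lesssim1$ on $\mathcal H$. Near the origin this uses Hardy's inequality and $a<\frac12$, and at infinity it uses $\nu>1$. Proposition \ref{positivity} and the Lax--Milgram theorem give a unique solution $h$ that is orthogonal to $o$ in $\mathcal H$. It satisfies $\|h\|_*\lesssim1$.

Let $\frac14\le r(x)\le 3$ and $d=\max(d(x),r_0)$. The set $B(x,d/2)$ has $\gtrsim1/d$ disjoint images under $D_N$. Hence the mean of $|h|^2$ over it is $\lesssim\|h\|_*^2$. Interior estimates give $|h(x)|\lesssim1$. Near the origin $L$ has uniformly smooth coefficients, and the bound follows from the corresponding one for the Newtonian potential in $\R^3$. At infinity $h\to0$ and $|\Rm|=O(\ell^{-6})$. Therefore $r^{-\nu/2}$ is a barrier for $|h|$ outside a fixed ball.
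\end{proof}

\section{Shrinking solitons}\label{sec-sol}

In this section $\kappa\in[\eps,3\eps]$.

\subsection{An approximate solution}
Put $W=\eps/(2r)$ and $U_1=U-W$. Consider the circle bundle over $\R^3\setminus\{0,p_1,\dots,p_N\}$ with $d\eta=*dU_1$. Let $M_N$ be obtained from it by adding a fixed point over each of the $N+1$ punctures. The fixed point over $0$ has the opposite sign to the others. On $\{r\ge\eps^{1/2}\}$ we have the hyperk\"ahler metric $g_1=U_1dx^2+U_1^{-1}\eta^2$. Set
\[
u_1=u-\eps r,\qquad o_1=\nabla^2u_1-g_1 .
\]
Again $\Delta u_1=4$, so $o_1$ is traceless, divergence-free and in the kernel of $L_{g_1}$.

Let $\rho^2=2(1-\eps)r$. On the end, identify the bundle with $\R^4/\mathbb Z_k$ in radial gauge, the circle acting by the Hopf action. If $\delta$ denotes the flat metric, then
\[
g_1-\delta=O(\rho^{-4}),\qquad u_1-\rho^2/2=O(\rho^{-2}),
\]
with derivatives and uniformly in $N$.

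Let $\chi(r)$ equal $1$ for $r\le\frac14$ and $0$ for $r\ge\frac12$. Define
\[
\bar g=\bar U\,dx^2+\bar U^{-1}\eta^2,\qquad\bar U=U_1+2\chi W,\qquad\bar X=\kappa(1-\chi)\nabla u_1 .
\]
On $\{1\le\eps^{1/2}\rho\le2\}$ we interpolate between this pair and $(\delta,\kappa\rho\partial_\rho)$, and we use the latter for $\rho\ge2\eps^{-1/2}$. Near the origin $\bar U=U+W$. There $\bar g$ is a smooth perturbation, of relative size $O((r+\eps)^2)$, of the Taub--NUT metric
\[
g_T=(\tfrac12+W)\,dx^2+(\tfrac12+W)^{-1}\eta_T^2,\qquad d\eta_T=-*dW .
\]

We identify invariant tensors on $M_0$ and on $M_N\cap\{r>0\}$ through their components in the coframes $(\eta,dx)$. Near $p_j$ the two connection forms differ by a smooth one-form of size $O(\eps)$ pulled back from $\R^3$. So the identification is smooth there. The metrics, connections and curvatures of $g_0$ and $\bar g$ then differ by $\lesssim\eps(1+1/r)$ in scale-invariant norms, for $r\geq\eps^{3/4}$ and $\rho\le\eps^{-1/2}$. It follows that
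\begin{equation}\label{o1}
\int_{r\ge\eps^{1/2}}|o_1|^2d\mu=4\pi+o(1),\qquad\int\langle Z,o_1\rangle\,d\mu\gtrsim N^2 .
\end{equation}

Let $\bar\ell=\min(\ell,r+\eps)$, and fix $a=\frac14$, $\nu=\frac74$, $m=10$ and a H\"older exponent $\alpha$. Let $w$ be a weight comparable to $(r+\eps)^{-a}$ for $r\le3$ and to $\rho^{-\nu}+\eps^{\nu/2}$ for $r\ge3$. Using scale-invariant H\"older norms on unwrapped balls of radius $c\bar\ell$, put
\[
\|h\|=\sup w^{-1}|h|_{C^{m+2,\alpha}},\qquad\|F\|'=\sup w^{-1}\bar\ell^2|F|_{C^{m,\alpha}} .
\]

\begin{lemma}\label{error}
We have $\|\Sol_\kappa(\bar g,\bar X)\|'\lesssim\eps$.
\end{lemma}
\begin{proof}
For $r\ge\frac12$ and $\rho\le\eps^{-1/2}$ the error is exactly $\kappa o_1$. In the interpolation region it is $O(\rho^{-6})$, and beyond that region it vanishes. For $\frac14\le r\le\frac12$ it is $O(\eps)$. For $r\le\frac14$ it is $\Ric(\bar g)-\kappa\bar g$. The formulas for the curvature of a circle bundle give, in the orthonormal frame,
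\[
\Ric_{00}=-\frac{2\nabla U\cdot\nabla W}{\bar U^3},\quad \Ric_{0\cdot}=\pm\frac{2\nabla U\times\nabla W}{\bar U^3},\quad\Ric_{ab}=\frac{2(\nabla U\cdot\nabla W)\delta_{ab}-U_aW_b-U_bW_a}{\bar U^3}.
\]
This is $O(\eps/r)$, with derivatives, for $r\ge\eps$. For $r\le\eps$, comparison with $g_T$ gives $\bar\ell^2|\Ric|=O(\eps^2)$, with derivatives.
\end{proof}

\subsection{The linearized equation}
Fix a nonzero bump function $\vartheta\ge0$ supported in $[2,3]$, and let $Y=\eps\,\vartheta(\eps^{1/2}\rho)\,\rho\partial_\rho$. We look for
\begin{equation}\label{ansatz}
g=\bar g+h,\qquad X=\bar X+cY-V(g,\bar g).
\end{equation}
The linearization of $2\Sol_\kappa(g,X)-2tZ$ is
\[
\mathcal P(h,c,t)=-L_{\bar g}h+\Li_{\bar X}h-2\kappa h+c\,\Li_Y\bar g-2tZ .
\]

\begin{prop}\label{inverse}
The operator $\mathcal P$ has a linear right inverse on invariant tensors such that
\[
\|h\|+\eps^{-\nu/2}|c|+N|t|\lesssim\|F\|'.
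\]
\end{prop}
\begin{proof}
We use three models. The first is $g_0$, for which we have Proposition \ref{inverse-ALE} and the Schauder estimates.

The second is $g_T$, which is a fixed metric up to scale. On circle-invariant tensors, $L_{g_T}$ is asymptotic to the Laplacian of $\R^3$. So it is Fredholm for the weights $(r+\eps)^{-a}$ with $0<a<1$, and its cokernel equals its decaying kernel. A decaying element of the kernel is $O(r^{-1})$, so it has $Q=0$. By \eqref{Q}, with the orientation reversed, it is traceless and $\varphi^a=\nabla q^a$. Here $(\frac12+W)q^a$ is harmonic, has at most a simple pole, and grows sublinearly. Hence each $\varphi^a$ is a multiple of $\nabla(\frac12+W)^{-1}$. The kernel is thus the vector representation of $SO(3)$, which has no $D_N$-invariant element. So $L_{g_T}$ is invertible on invariant tensors, uniformly in $N$.

The third is the Gaussian soliton. Rescale to $\kappa=1$ and lift to $\R^4$, with coordinate $y$. The equation becomes
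\[
-\Delta h+y\cdot\nabla h=\tilde F:=F-c\,\Li_Y\delta .
\]
Let $0<\nu<2$ and $|F|\le|y|^{-2}(1+|y|^{-\nu})$. Traceless Hopf-invariant constant tensors form the vector representation of $SO(3)$. So the Gaussian mean of an invariant tensor is a multiple of $\delta$. Since $\int e^{-|y|^2/2}\dv Y=\int e^{-|y|^2/2}\,Y\cdot y>0$, there is a bounded choice of $c$ for which $\tilde F$ has mean zero. Put $h=\int_0^\infty P_s\tilde F\,ds$, where $P_s$ is the Ornstein--Uhlenbeck semigroup. By Mehler's formula, the integral over $s\le1$ is $O(1+|y|^{-\nu})$, and for $s\ge1$
\[
|P_s\tilde F(y)|\le C\min\{(1+e^{-s}|y|)^{-2},\ e^{-s}(1+|y|)\}.
\]
Thus $|h|\le C(1+|y|^{-\nu})$. For $|y|\le 2$, the derivative bounds follow from elliptic estimates. For large $|y|$, note that $h(y/\sqrt{-2s})$ solves a heat equation on $\{\frac12\le|y|\le2\}\times[-1,0)$. Its source is bounded in $C^{m,\alpha}$ in space, uniformly in $s$. The interior Schauder estimates for such sources \cite{Bra} give the $C^{m+2,\alpha}$ bounds at scale $|y|$.

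Now split $F$ into three pieces by cutting at $r\approx\eps^{1/2}$ and at $\rho\approx\eps^{-1/4}$, and solve each piece in its model. Cut off the Taub--NUT solution at $r\approx\eps^{1/4}$. Cut off the solution on $M_0$ at $r\approx\eps^{3/4}$ and at $\rho\approx\eps^{-3/8}$. Cut off the Gaussian solution at $\rho\approx\eps^{-1/8}$. Add the results.

On the support of each term, $\mathcal P$ differs from the model operator by a relative error $\lesssim\eps^{1/4}$. For $\rho\ge2\eps^{-1/2}$, where the drift term is large, it equals the model operator. Each cutoff is separated from the support of the corresponding source by a factor of at least $\eps^{-1/8}$ in $r$ or $\rho$. The model inverses do not depend on the exponents. Shifting $a$ or $\nu$ by $\frac18$ in the favourable direction shows that the commutator terms are $\lesssim\eps^{1/64}\|F\|'$. We have obtained a right inverse up to an operator of norm $\lesssim\eps^{1/64}$, and a Neumann series completes the proof.
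\end{proof}

The next statement allows a small source $E$, which is needed only in Section \ref{sec-cap}.

\begin{prop}\label{nonlinear}
Let $E$ be invariant, supported in a compact subset of $\{\rho\ge3\eps^{-1/2}\}$, and satisfy $\|E\|'\le\eps$. Then there is $(h,c,t)$ with $\|h\|+\eps^{-\nu/2}|c|+N|t|\lesssim\eps$ such that the pair \eqref{ansatz} satisfies
\begin{equation}\label{projected}
\Sol_\kappa(g,X)+E=tZ .
\end{equation}
The solution depends continuously on $(\kappa,E)$, for local $C^m$ convergence of $E$ and local $C^{m+2}$ convergence of $h$.
\end{prop}
\begin{proof}
The nonlinear terms have the form $h*\nabla^2h$, $\nabla h*\nabla h$, $\Rm*h*h$ and $c\,\Li_Yh$, with coefficients smooth in $h$. None of them contains $\bar X$. Since $\eps w\le C\eps^{3/4}$, Lemma \ref{error} and Proposition \ref{inverse} show that the usual iteration is a contraction on a ball of radius $\eps(\log N)^C$. Each step of the iteration is continuous under bounded, locally uniform convergence of the data. The convergence of the iteration is uniform, and interpolation gives the last assertion.
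\end{proof}

\subsection{The obstruction}
For the solution of Proposition \ref{nonlinear}, put $\tau=t\int\langle Z,o_1\rangle d\mu$. By \eqref{o1}, $\tau=0$ if and only if $t=0$.

\begin{prop}\label{obstruction}
As $N\to\infty$, uniformly in $\kappa$ and $E$,
\[
\tau=4\pi\kappa-8\pi\eps+o(\eps).
\]
\end{prop}
\begin{proof}
Write $T_\lambda=\{d\le\lambda\}$. On $T_{0.4}$ we have $\bar g=g_1$, $|\nabla^jh|\lesssim\eps\ell^{-j}$ and $|X|\lesssim\eps/\ell$. By \eqref{ell}, $\|X\|_{L^2(T_{0.4})}\lesssim\eps$ and $\sup_{T_{0.4}}|X|\lesssim1$. Also $\|Z\|_{L^2}\lesssim N^2$, so $\|tZ\|_{L^2}\lesssim|\tau|$.

\emph{Step 1. We claim that on $T_{0.35}$}
\begin{equation}\label{L2}
\|\nabla X\|_{L^2}+\|X/\ell\|_{L^2}+\|\Ric(g)\|_{L^2}\lesssim\eps+|\tau| .
\end{equation}
Applying $\beta_g$ to \eqref{projected} gives $\Delta_gX+\Ric(g)X=2t\beta_gZ$. Let $\phi$ be a cutoff supported in $T_{0.4}$ and equal to $1$ on $T_{0.35}$. Test the equation with $\phi^2X$, and use $|\Ric(g)|\le|\nabla X|+2\kappa+|tZ|$. We get
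\[
\|\phi\nabla X\|^2\lesssim\eps^2+\|\phi\nabla X\|\,\|X\|\sup|X|+\|tZ\|\big(\|\phi\nabla X\|+\eps\big).
\]
This bounds $\|\phi\nabla X\|$, and therefore the Ricci tensor. The bound on $X/\ell$ is \eqref{ell} applied to $\phi|X|$.

\emph{Step 2. The nonlinear terms near the polygon.} Split $h=h'+h''$ by a cutoff, with $h'$ supported in $T_{0.3}$ and $h''=0$ on $T_{1/4}$. Let $g'=g_1+h'$. We claim that
\begin{equation}\label{step2}
\Big|\int\langle\Ric(g'),o_1\rangle\,d\mu\Big|\lesssim\eps(\eps+|\tau|).
\end{equation}
The tensor $\Ric(g')$ is supported in $T_{0.3}$, and its $L^2$ norm is $\lesssim\eps+|\tau|$. On $T_{0.3}$, the tensors $\nabla^2_{g'}u_1-g'-o_1$ and $h'*o_1$ are $\lesssim\eps/\ell$, so their $L^2$ norms are $\lesssim\eps$. Up to an admissible error, the integral in \eqref{step2} is therefore
\[
\int\langle\Ric(g'),\nabla^2_{g'}u_1-g'\rangle_{g'}\,d\mu_{g'}=\int\big(\tfrac12\Delta_{g'}u_1-1\big)R_{g'}\,d\mu_{g'},
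\]
where we used the contracted Bianchi identity. As $|\Delta_{g'}u_1-4|\lesssim\eps/\ell$, we are left with $\int R_{g'}d\mu_{g'}$. Its first variation at the Ricci-flat metric $g_1$ vanishes. Hence it is $\lesssim\eps^2\int_{T_{0.3}}\ell^{-2}d\mu\lesssim\eps^2$. This proves \eqref{step2}.

\emph{Step 3. The pairing.} Let $\zeta$ be a cutoff supported in $\{r\ge\eps^{1/2},\ \rho\le2\eps^{-1/4}\}$ and equal to $1$ on $\{r\ge2\eps^{1/2},\ \rho\le\eps^{-1/4}\}$. Then $\tau=\int\langle\Sol_\kappa(g,X),\zeta o_1\rangle d\mu$. On the support of $\zeta$, the tensor $\bar h=\bar g-g_1$ is $O(\eps/r)$ and vanishes for $r\ge\frac12$. There we write
\[
\Sol_\kappa(g,X)=\kappa o_1+D\Ric_{g_1}(\bar h)+\Ric(g')+\Big[D\Ric_{g_1}(h'')+\tfrac12\Li_{X-\kappa\nabla u_1}g_1\Big]+R_1+R_2 .
\]
Here $R_1=\frac12\Li_X(\bar h+h)-\kappa(\bar h+h)$. The remainder $R_2$ is quadratic in $(\bar h,h)$ and vanishes on $T_{1/4}$. We pair each term with $\zeta o_1$.

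By \eqref{o1}, the first term contributes $4\pi\kappa+o(\eps)$. The third is estimated in \eqref{step2}.

Outside $T_{1/4}$, we have $|R_1|+|R_2|\lesssim\eps^2(1+r^{-4})$, which contributes $\lesssim\eps^{3/2}$. On $T_{1/4}$, we have $|R_1|\lesssim\eps(|\nabla X|+|X|/\ell+\eps)$ and $\|o_1\|_{L^2}\lesssim1$. By \eqref{L2}, this contributes $\lesssim\eps(\eps+|\tau|)$.

The tensor $o_1$ is annihilated by the divergence and by the adjoint of $D\Ric_{g_1}$. After integration by parts, the bracket therefore contributes only where $\zeta$ is not constant. The shell $r\approx\eps^{1/2}$ gives $\lesssim\eps\,r^{1-a}$. The shell $\rho\approx\eps^{-1/4}$ gives $\lesssim\eps\rho^{-2-\nu}$. Both are $o(\eps)$.

\emph{Step 4. The contribution of the reversed centre.} In the same way, the pairing of $D\Ric_{g_1}(\bar h)$ is an integral over the shell $r\approx\eps^{1/2}$. Up to a relative error $O(\eps^{1/2})$, we may replace $g_1$ there by the flat metric with $U_1\equiv\frac12$ and $d\eta=0$. We may likewise replace $o_1$ by the constant tensor $o|_{x=0}$, and $\bar h$ by
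\[
4W\,J,\qquad J=\mathrm{diag}(-1,1,1,1)\quad\text{in the frame }(e_0,\dots,e_3).
\]
Since $\beta(WJ)=0$ and $\Delta_xW=-2\pi\eps\,\delta_0$, we have, as distributions,
\[
D\Ric(4WJ)\,d\mu=-\tfrac12\Delta_x(4W)\,J\,dx=4\pi\eps\,J\,\delta_0 .
\]
The adjoint of $D\Ric$ kills constant tensors. So the shell integral is the pairing of this distribution with $(\zeta-1)\,o|_{x=0}$, which is $-4\pi\eps\langle J,o|_{x=0}\rangle$. By Lemma \ref{lemma-o}, $\langle J,o|_{x=0}\rangle=-2o(e_0,e_0)=2$. The contribution is thus $-8\pi\eps+o(\eps)$.

Altogether $\tau=4\pi\kappa-8\pi\eps+o(\eps)+o(|\tau|)$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-AC}]
Take $E=0$. The continuous function $\kappa\mapsto\tau$ changes sign on $[\eps,3\eps]$. At a zero we have $\Sol_\kappa(g,X)=0$, and $(g,X)$ is smooth by elliptic regularity. The metric is complete, $|\Rm|=O(\rho^{-2})$, and $X$ grows linearly.

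A shrinking soliton with bounded curvature and complete vector field is a gradient soliton \cite{Nab}. A gradient shrinking soliton whose Ricci curvature tends to zero at infinity is asymptotically conical \cite{MW}. Every asymptotically conical gradient shrinking soliton models a finite-time singularity of a Ricci flow on a closed manifold \cite{Sto}.

The circle action on $M_N$ is semifree, with orbit space $\R^3$ and $N+1$ fixed points. So $M_N$ is simply connected and $\chi(M_N)=N+1$. As it has one end, $b_2(M_N)=N$. A shrinking gradient K\"ahler--Ricci soliton of complex dimension two whose scalar curvature tends to zero is either flat or the soliton of \cite{FIK}, see \cite{CDS}. Both have $b_2\le1$, so $g$ is not K\"ahler.
\end{proof}

\section{Closing the end}\label{sec-cap}

Far out on the end, the circle is short and the soliton field is large. Where the length of the circle times $|X|$ equals $4\pi$, the end can be closed by a family of Hamilton's cigars parametrized by $S^2$. In this section we assume \eqref{nonres}. We rescale the solution $(g,X)$ of Proposition \ref{nonlinear} to $\kappa=1$, write $\Sol=\Sol_1$, and let $\rho$ be the rescaled radius. With $X_0=\rho\partial_\rho$ we then have, for large $\rho$ and $j\le m+1$,
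\begin{equation}\label{incoming}
\rho^j|\nabla^j(g-\delta)|+\rho^{j+1}|\nabla^j(X-X_0)|\lesssim\theta:=\eps^{15/8}.
\end{equation}
The corresponding H\"older bounds hold for $g$ in $C^{m+2,\alpha}$ and for $X$ in $C^{m+1,\alpha}$.

\subsection{A K\"ahler model}
Put $s=\rho^2/2$. Then $\delta=ds^2/(2s)+2s\sigma^2+2s\check g$. Here $\check g$ is the round metric of curvature $4$ on $S^2$, and $\sigma$ is the Hopf connection form, of period $2\pi/k$. Let $s_0=k+2$ and $\xi=s_0-s$, and define
\[
g_K=\frac{ds^2}{\Phi}+\Phi\sigma^2+2s\check g,\qquad X_K=\Phi\partial_s=\nabla s,\qquad\Phi(s)=2s-\frac{2s_0^2}{s}e^{-\xi}.
\]
For any $\Phi$, this metric is K\"ahler with K\"ahler form $d(s\sigma)$ and Ricci form $d\big((2-\frac12\Phi'-\frac{\Phi}{2s})\sigma\big)$. So $\Sol(g_K,X_K)=0$ is the equation $\Phi'+\Phi/s-\Phi=4-2s$, which our $\Phi$ solves. As $\Phi(s_0)=0$ and $\Phi'(s_0)=-2k$, the metric extends smoothly over a two-sphere at $\xi=0$. We work on the disc bundle
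\[
\mathcal Z=\{0\le\xi\le\xi_*\},\qquad\xi_*=(\log N)^2 .
\]
Quantities that are $O(e^{-c\xi_*})$ are smaller than any power of $\eps$, and we call them \emph{negligible}.

On $\mathcal Z$ we measure tensors with $s_0g_K$. Up to a relative error $\lesssim\eps$, this metric is locally the product of $\R^2$ with the cigar
\[
\Sigma:\quad\frac{d\xi^2}{2(1-e^{-\xi})}+2(1-e^{-\xi})\,d\phi^2,\qquad f=-\xi .
\]
We use $L^2$ norms with respect to $e^\xi d\xi\,d\omega$, where $d\omega$ is the probability measure on $S^2$. This is a constant multiple of $e^{-s}d\mathrm{vol}$. The group $SU(2)$ acts on $\mathcal Z$ by isometries. Let $\|v\|_{i,p}$ be the sum of the $L^2$ norms of the $\nabla^{i'}\Li_{\Omega_1}\cdots\Li_{\Omega_{p'}}v$, where $i'\le i$, $p'\le p$ and the $\Omega_l$ run through a basis of $\mathfrak{su}(2)$.

The linearization of $g'\mapsto2\Sol(g',X_K-V(g',g_K))$ at $g_K$ is
\[
\mathcal A=-(\Delta-\nabla_{\nabla s}+2\Rm*).
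\]
Here all operators are those of $s_0g_K$, and $\mathcal A$ is self-adjoint with Dirichlet conditions. The soliton identities give $\mathcal A\Ric(g_K)=-\frac2{s_0}\Ric(g_K)$. Let $e$ be $\Ric(g_K)$, cut off near $\partial\mathcal Z$. Then $|e|\lesssim e^{-\xi}$. For a tensor $F$, define a function on $S^2$ by $F^\parallel=\int\langle F,e\rangle e^\xi d\xi$.

\begin{lemma}\label{cap-linear}
The Dirichlet problem $\mathcal Av=F$ is uniquely solvable for circle-invariant tensors, and for each fixed $p$
\begin{align}
\|v\|_{2,p}&\lesssim N^{7/4}\|F\|_{0,p},\label{rough}\\
\|v\|_{2,p}&\lesssim\|F\|_{0,p+2}+N\|F^\parallel\|_{H^{p+2}(S^2)}.\label{smooth}
\end{align}
\end{lemma}
\begin{proof}
First consider the model operator on $\Sigma$, acting on rotationally invariant sections of $S^2(T^*\Sigma\oplus\R^2)$. Its essential spectrum is $[\frac12,\infty)$. On multiples of the metric of $\Sigma$ it is $-\Delta_f-R$. This operator has the positive $L^2$ null function $R=2e^{-\xi}$, so it is nonnegative with simple kernel. On all other components it is $-\Delta_f$ or $-\Delta_f+R$, which are positive. So the model operator has a gap above its kernel, which is spanned by $\Ric(\Sigma)$.

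Write $v=\lambda e+v^\perp$, where $\lambda$ is a function on $S^2$ and $(v^\perp)^\parallel=0$. The quadratic form of $\mathcal A$ is the sum of the horizontal Dirichlet energy and the form of the model on the fibres, up to $o(1)\|v\|_{1,0}^2$. Also $e\to\Ric(\Sigma)$ in $L^2$. Hence
\[
(\mathcal Av^\perp,v^\perp)\ge c\|v^\perp\|_{1,0}^2 .
\]

The operator $\mathcal A$ and this splitting commute with $SU(2)$. So we may work in the isotypic component of spin $j$, in which $\lambda$ is a spherical harmonic of degree $j$. The generators of $SU(2)$ and their first derivatives have norm $O(N)$, so $j\|v^\perp\|\lesssim N\|v^\perp\|_{1,0}$. Up to a negligible multiple of $\lambda$,
\[
\mathcal A(\lambda e)=\frac2{s_0}\Big(\frac{j(j+1)}s-1\Big)\lambda e-2\nabla_{\nabla\lambda}e .
\]
The last term is pointwise orthogonal to $e$, because $|e|$ depends only on $s$. Its norm is $\lesssim\eps^2j\|\lambda\|$, because horizontal derivatives of $e$ are $\lesssim\eps e^{-\xi}$. Since $|1/s-1/s_0|\lesssim\eps^2$, we get
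\[
|(\mathcal A(\lambda e),v^\perp)|\lesssim\eps^2(1+j)\|\lambda\|\,\|v^\perp\|_{1,0},\qquad|(\mathcal A(\lambda e),\lambda e)|\gtrsim\eps^2\gamma_j\|\lambda\|^2 .
\]
Here $\gamma_j=|j(j+1)-s_1|$, and $1/s_1$ is the mean of $1/s$ for the measure $|e|^2e^\xi d\xi$. We have $|s_1-k|\lesssim1$, so \eqref{nonres} gives $\gamma_j\ge\frac12k^{1/4}$.

Pair the equation first with $v^\perp$ and then with $\lambda e$. As $\eps^2(1+j)^2\lesssim\eps\gamma_j$, the coupling term can be absorbed, and we obtain
\[
\|v^\perp\|_{1,0}\lesssim\|F\|+\eps^2(1+j)\|\lambda\|,\qquad\gamma_j\|\lambda\|\lesssim N^2\|F^\parallel\|+(1+j)\|F\| .
\]
Now $N^2/\gamma_j\lesssim\min\{N^{7/4},N(1+j)^2\}$ and $(1+j)/\gamma_j\lesssim\min\{N^{1/4},1+j\}$. Summing over $j$ and applying elliptic estimates at unit scale gives \eqref{rough} and \eqref{smooth}. Solvability follows from self-adjointness.
\end{proof}

\subsection{Attaching the cap}
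Let $\mathcal N=\{\xi_*/2\le\xi\le3\xi_*/4\}$. Let $\mathcal E$ be the set of invariant tensors supported in $\mathcal N$ whose Euclidean $C^{m,\alpha}$ norm is at most $N^{-20}$. After scaling back, these are admissible in Proposition \ref{nonlinear}.

\begin{prop}\label{cap}
Let $E\in\mathcal E$, and let $(g,X)$ be the solution of \eqref{projected}. Let $\overline M_N$ be obtained from $M_N$ by replacing its end with $\mathcal Z$. There is an invariant pair $(\tilde g,\tilde X)$ on $\overline M_N$, equal to $(g,X)$ on $\{\xi\ge3\xi_*/4\}$, such that
\[
\Sol(\tilde g,\tilde X)=tZ-E+E'\quad\text{with }E'\in\mathcal E .
\]
The tensor $E'$ depends continuously on $(\kappa,E)$ in the $C^m$ topology.
\end{prop}
\begin{proof}
\emph{Step 1. Position of the cap.} Let $\tr_\Sigma$ denote the $\delta$-trace over the plane spanned by the radial and Hopf directions. On $S^2$ define
\[
\psi=-\tfrac14\tr_\Sigma(g-\delta)\big|_{s=s_0}.
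\]
Let $\Psi$ be the diffeomorphism $\rho\mapsto e^{\psi}\rho$. It preserves $X_0$ and moves $\xi$ by $\lesssim N\theta=o(1)$. The pair $(g',X')=\Psi^*(g,X)$ satisfies \eqref{incoming} for $j\le m$. Pulling back by $\Psi$ adds $4\psi$ to $\tr_\Sigma(g-\delta)$, up to terms $\lesssim\theta^2$. Hence $h_0=(g'-\delta)|_{s=s_0}$ satisfies
\begin{equation}\label{matching}
|\tr_\Sigma h_0|\lesssim\theta^2,
\end{equation}
and the same holds for its derivatives on $S^2$ of order at most $6$.

Let $\chi_1$ equal $1$ for $\xi\le\xi_*/8$ and $0$ for $\xi\ge\xi_*/4$. Let $\chi_2$ equal $0$ for $\xi\le1$ and $1$ for $\xi\ge2$. On $\mathcal Z$ put
\[
\hat g=\delta+\chi_1(g_K-\delta)+\chi_2(g'-\delta),\qquad\hat X=X_0+\chi_1(X_K-X_0)+\chi_2(X'-X_0),
\]
and $F=\Sol(\hat g,\hat X)+\Psi^*E$. Note that $F=0$ for $\xi\ge\xi_*/4$. We claim that
\begin{equation}\label{F}
\|F\|_{0,6}\lesssim\theta,\qquad\|F^\parallel\|_{H^6(S^2)}\lesssim\eps\theta .
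\end{equation}
The terms caused by $\chi_1$ are negligible. For $\xi\le2$, $F$ is the change in $\Sol$ under a perturbation of $(g_K,X_K)$ of relative size $\lesssim\theta$. For $\xi\ge2$, $F$ is a second difference of $\Sol$ at the Gaussian soliton. Its two directions are $(g_K-\delta,X_K-X_0)$, of relative size $\lesssim e^{-\xi}$, and $(g'-\delta,X'-X_0)$, of relative size $\lesssim\theta$. So $|F|\lesssim\theta e^{-\xi}$, and the same holds for its angular derivatives. This is the first bound.

Now freeze coefficients in this expression. We replace $s_0g_K$ by $\Sigma\times\R^2$, replace $g'-\delta$ by the tensor with constant components $h_0(\omega)$, and drop $X'-X_0$ and the terms quadratic in $h_0$. By \eqref{incoming}, this changes $F$ by $\lesssim\eps\theta e^{-\xi}$. What remains is
\[
\tfrac12\mathcal A(\chi_2h_0)+\tfrac12\Li_{\beta(\chi_2h_0)}g_{\Sigma\times\R^2},
\]
computed on the model. Pair it with $e^\xi\Ric(\Sigma)$ over $\{\xi\le T\}$. On the cigar, $\mathcal A\Ric=0$ and $\dv(e^\xi\Ric)=0$, so only boundary terms remain. As $T\to\infty$, the derivatives of $h_0$ tend to zero, while $\Ric=e^{-\xi}g_\Sigma$. The boundary terms therefore converge to a constant multiple of $\tr_\Sigma h_0$. By \eqref{matching}, this gives the second bound in \eqref{F}.

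\emph{Step 2. Solving on $\mathcal Z$.} We solve
\begin{equation}\label{capeq}
\Sol\big(\hat g+v,\hat X-V(\hat g+v,\hat g)\big)+\Psi^*E=0,\qquad v|_{\partial\mathcal Z}=0 .
\end{equation}
This has the form $\mathcal Av=-2F+\mathcal Bv+\mathcal Q(v)$, where $\|\mathcal Bv\|_{0,4}\lesssim\theta\|v\|_{2,4}$ and $\mathcal Q$ is at least quadratic. The fibres of $\mathcal Z$ have dimension two, so $H^2\subset L^\infty$ and $H^1\subset L^4$ on them. Moreover, $H^4(S^2)$ is an algebra and the weight $e^\xi$ is at least $1$. Hence, for small $v$ and $v'$,
\[
\|\mathcal Q(v)-\mathcal Q(v')\|_{0,4}\lesssim(\|v\|_{2,4}+\|v'\|_{2,4})\|v-v'\|_{2,4}.
\]
By \eqref{smooth} and \eqref{F}, $v_1=-2\mathcal A^{-1}F$ satisfies $\|v_1\|_{2,4}\lesssim\theta$. Since $N^{7/4}\theta=\eps^{1/8}$, estimate \eqref{rough} shows that $v\mapsto v_1+\mathcal A^{-1}(\mathcal Bv+\mathcal Q(v))$ is a contraction of the ball of radius $\theta$ about $v_1$. Its fixed point is invariant and solves \eqref{capeq}. It satisfies $|v|\lesssim\theta e^{-\xi/2}$. It is H\"older continuous and $\nabla v$ lies in every $L^p$, so $v$ is $C^{2,\alpha}$ in the interior.

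\emph{Step 3. Patching.} We attach $\mathcal Z$ to $M_N$ by $\Psi$. On $\{\xi_*/3\le\xi\le4\xi_*/5\}$, the tensor $v'=\Psi_*v$ is negligible and solves the elliptic equation
\[
\Sol\big(g+v',X-V(g+v',g)\big)=\Sol(g,X).
\]
Its coefficients involve only $g\in C^{m+2,\alpha}$ and $X\in C^{m+1,\alpha}$. By the Schauder estimates, $v'$ is negligible in $C^{m+2,\alpha}(\mathcal N)$.

Let $\chi_3$ equal $1$ for $\xi\le\xi_*/2$ and $0$ for $\xi\ge3\xi_*/4$. On $\{\xi\ge\xi_*/3\}$ define $\tilde g=g+\chi_3v'$ and $\tilde X=X-V(\tilde g,g)$. On the rest of $\mathcal Z$ use the solution of \eqref{capeq}. The additional error $E'$ is supported in $\mathcal N$ and negligible in $C^{m,\alpha}$, so $E'\in\mathcal E$. Continuity follows from Proposition \ref{nonlinear}, the contraction in Step 2, and interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-compact}]
The set $[\eps,3\eps]\times\mathcal E$ is convex, and it is compact when $\mathcal E$ has the $C^m$ topology. By Propositions \ref{obstruction} and \ref{cap}, the continuous map
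\[
(\kappa,E)\longmapsto\Big(\kappa-\frac\tau{4\pi},\ E'\Big)=\big(2\eps+o(\eps),\ E'\big)
\]
sends this set into itself. Schauder's theorem gives a fixed point. There $t=0$ and $E'=E$, so $\Sol(\tilde g,\tilde X)=0$ on the closed manifold $\overline M_N$. In harmonic coordinates, this equation and $\Delta\tilde X+\Ric(\tilde X)=0$ form an elliptic system, so the soliton is smooth. Compact shrinking solitons are gradient solitons \cite{Per}.

The circle acts semifreely on $\overline M_N$, and the orbit space is a closed three-ball. The fixed set consists of a two-sphere, $N$ points of one sign and one point of the other sign. Hence $\overline M_N$ is simply connected and $\chi=N+3$. By the $G$-signature theorem \cite{AS}, its signature is the signed count of the isolated fixed points, which is $1-N$ for one of the orientations. By \cite{Fin} and the Poincar\'e conjecture, a closed simply connected four-manifold with a circle action is a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. It follows that $\overline M_N\cong\CP^2\#N\overline{\CP}{}^2$, and $2\chi-3|\mathrm{sign}|=9-N$.

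For $N>9$ this manifold carries no Einstein metric, by the Hitchin--Thorpe inequality. A compact K\"ahler shrinking soliton is a del Pezzo surface, so it has $b_2\le9$. Therefore $\tilde g$ is neither Einstein nor K\"ahler.
\end{proof}

\end{document}
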